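\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Cin}{C_{\mathrm{in}}}
\newcommand{\Cout}{C_{\mathrm{out}}}
\newcommand{\rout}{r_{\mathrm{out}}}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\Div}{Div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stability of Reissner--Nordstr\"om with massive Dirac fields]{Nonlinear stability of Reissner--Nordstr\"om black holes for the massive Einstein--Dirac--Maxwell system in spherical symmetry}
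\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove that the full subextremal Reissner--Nordstr\"om family is nonlinearly stable for the spherically symmetric Einstein--Dirac--Maxwell system, for arbitrary positive fermion masses and arbitrary fermion charges. Small finite energy data give rise to a black hole with a complete future null infinity. In every region of bounded radius, including the event horizon, the Dirac fields decay and the metric approaches the Reissner--Nordstr\"om family. The charge of the black hole always converges. Its mass is shown to converge whenever the Newtonian and Coulomb forces on each fermion differ in magnitude, and in particular near Schwarzschild. This gives a dynamical counterpart of the static no-hair theorem of Finster, Smoller and Yau.
\end{abstract}

\maketitle
\tableofcontents

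%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%

This paper concerns the long time behaviour of a black hole surrounded by self-gravitating, massive, charged matter of spin $\frac12$. Finster--Smoller--Yau \cite{FSY} proved that a static, spherically symmetric black hole with a regular nondegenerate horizon cannot carry such matter. They took this as an indication that Dirac particles cannot stay around a black hole in the course of the evolution. We prove this dynamical statement near every subextremal Reissner--Nordstr\"om solution.

A spherically symmetric metric and an electric field $\mathcal F=\mathrm dA$ are written in double null coordinates as
\begin{align}
g=-4\Omega^2\di u\di v+r^2g_{S^2},\qquad \mathcal F=-2\Omega^2Qr^{-2}\di u\wedge\mathrm dv,
\end{align}
with $\Omega$, $r$ and $Q$ functions of $(u,v)$. The renormalized Hawking mass $\varpi$ is defined by
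\[
\mu:=g(\nabla r,\nabla r)=1-2\varpi r^{-1}+Q^2r^{-2}.
\]
We will always have $\p_ur<0$, and we set
\begin{align}
N=\frac{\Omega^2}{-\p_ur},\qquad \lambda=\p_vr=N\mu,\qquad \beta=\p_v\log\Omega,\qquad L=\p_v,\qquad Y=\Omega^{-2}\p_u .
\end{align}
In the coordinates $(v,r)$, which are regular at the event horizon,
\begin{align}\label{eq:Bondi}
g=-4N^2\mu\di v^2+4N\di v\di r+r^2g_{S^2}.
\end{align}
Fix a mass $M_0$ and a charge $Q_0$ with $|Q_0|<M_0$. The corresponding Reissner--Nordstr\"om solution has $N=1$, $\mu=\mu_0:=1-2M_0r^{-1}+Q_0^2r^{-2}$ and $\beta=\beta_0:=\frac12\mu_0'$. Its event horizon lies at $r_+=r_+(M_0,Q_0)$, where $r_+(M,Q)=M+\sqrt{M^2-Q^2}$.

The Einstein--Dirac--Maxwell system is
\begin{align}\label{eq:EDM}
G_{\mu\nu}=8\pi\big(T^{D}_{\mu\nu}+T^{M}_{\mu\nu}\big),\qquad
\nabla_\nu\mathcal F^{\mu\nu}=4\pi J^\mu,\qquad
(\Gamma^\mu D_\mu+m_j)\Psi_{j,a}=0,
\end{align}
where $D=\nabla-iq_jA$. As in \cite{FSY}, spherical symmetry is achieved by arranging the spinors $\Psi_{j,a}$ in filled shells. We allow any finite number of shells. The $j$-th shell has mass $m_j>0$, charge $q_j\in\mathbb R$ and angular quantum number $\kappa_j\in\mathbb Z\setminus\{0\}$; a single shell with $|\kappa|=1$ is the usual singlet state. Each shell is described by two complex functions $\psi_\pm(u,v)$. Dropping the index $j$, they solve
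\begin{align}\label{eq:Dirac}
D_v\psi_+=-i\Omega w\,\psi_-,\qquad D_u\psi_-=-i\Omega\bar w\,\psi_+,\qquad w=m+i\kappa r^{-1}.
\end{align}
The remaining equations are listed in \eqref{eq:system} and derived in Appendix \ref{app}. We work with the scalars
\begin{align}\label{eq:scalars}
\phi=\psi_-,\qquad \chi=(\Omega w)^{-1}\psi_+,\qquad \xi=iD_L\phi,\qquad \eta=D_Y(w\chi),\qquad \varrho=|\phi|^2+|\chi|^2 .
\end{align}
They do not depend on the choice of the coordinate $u$, so they are nondegenerate at the horizon. Squared moduli are summed over the shells.

Fix $R_0\geq 8M_0$, and let $r_0<r_+$ be the radius defined in \eqref{eq:r0}. The initial data are smooth solutions of the constraint equations on two null cones. One is an ingoing cone $\Cin\subset\{v=0\}$, along which $r$ decreases from $R_0$ to $r_0$. The other is the outgoing cone $\Cout=\{u=0,\ v\geq0\}$, on which we write $r=\rout(v)$. The size of the data is
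\begin{align}\label{eq:data}
\mathbf I={}&\int_{\Cin}\big(|\chi|^2+|\eta|^2\big)\di r+\int_{\Cout}\big(\varrho+|\xi|^2\big)\di v\notag\\
&+\sup_{\Cout}\big(|\varpi-M_0|+|Q-Q_0|+r|N-1|+r^2|\beta-\beta_0|\big).
\end{align}
Finally, let
\begin{align}
\DD=\{(v,r):\ v\geq0,\ r_0\leq r\leq\rout(v)\},\qquad M(v)=\varpi(v,r_0).
\end{align}
We regard $M(v)$ as the mass of the black hole at advanced time $v$.

\begin{thm}[Stability in the full subextremal range]\label{thm:main}
Let $|Q_0|<M_0$, and let the parameters $m_j>0$, $q_j$ and $\kappa_j$ be arbitrary. For every $\delta>0$ there is an $\ve_0>0$ with the following property. If $\mathbf I\leq\ve^2\leq\ve_0^2$, then the solution exists and is smooth on all of $\DD$, and the statements below hold.
\begin{enumerate}
\item \emph{(Orbital stability.)} One has $|M(v)-M_0|\leq\delta$ for all $v\geq0$, and in $\DD$
\begin{align}\label{eq:orbital}
|Q-Q_0|+|\phi|^2+r^{\frac12}|N-1|+r^{-\frac12}\big(|\varpi-M(v)|+|\chi|^2\big)+\int_{r_0}^{\rout(v)}\varrho\di r\lesssim\ve^2 .
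\end{align}
\item \emph{(Event horizon.)} There is a $u_{\mathcal H}>0$ such that $r\to\infty$ along every outgoing cone with $u<u_{\mathcal H}$, while every outgoing cone with $u>u_{\mathcal H}$ reaches a trapped sphere of radius $r_0$. Future null infinity is complete, and its past is bounded by the future complete null hypersurface $\mathcal H^+=\{u=u_{\mathcal H}\}$.
\item \emph{(Asymptotic stability of the family.)} There is a constant $Q_\infty$ such that, for every $R>r_0$,
\begin{align}\label{eq:asymp}
\lim_{v\to\infty}\ \sup_{r_0\leq r\leq R}\big(\varrho+|N-1|+|\varpi-M(v)|+|Q-Q_\infty|\big)=0 .
\end{align}
Moreover, the total variation of $M$ on $[v,v+1]$ and the difference $r|_{\mathcal H^+}(v)-r_+(M(v),Q_\infty)$ tend to zero as $v\to\infty$.
\end{enumerate}
\end{thm}

\begin{remark}
Data with small $\mathbf I$ are obtained as follows. On both cones take $\Omega$ equal to its Reissner--Nordstr\"om value and the tangential part of $A$ equal to zero. At the corner take the Reissner--Nordstr\"om values of $r$, $\p r$ and $Q$. Prescribe a smooth $\psi_+$ of size $\ve$ in $H^1(\Cin)$ and in $H^2(\Cout)$. Then \eqref{eq:Dirac} determines $\psi_-$, and the constraints are ordinary differential equations. On $\Cout$ they give $N=N_\infty+O(\ve^2r^{-1})$ with $N_\infty=1+O(\ve^2)$, and replacing $v$ by $N_\infty v$ yields $\mathbf I\lesssim\ve^2$. No decay rate is imposed on the spinors.
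\end{remark}

We call a number $M'>0$ \emph{noncritical} if
\begin{align}\label{eq:noncritical}
m_jM'\neq|q_jQ_0|\qquad\text{for every }j .
\end{align}
This means that the Newtonian and Coulomb forces on a distant fermion at rest differ in magnitude. Only finitely many values of $M'$ are critical.

\begin{thm}[Convergence to a single black hole]\label{thm:noncrit}
Suppose in addition that $M_0$ is noncritical. Then, for $\ve$ sufficiently small,
\begin{align}\label{eq:noncritest}
\sup_{\DD}\big(|\varpi-M_0|+r|N-1|+\varrho\big)+\sup_{v\geq0}\int_{r_0}^{\rout(v)}|\eta|^2\di r+\iint_{\DD}\frac{\varrho}{r^2}\di r\di v+\int_0^\infty\Big|\frac{\mathrm dM}{\mathrm dv}\Big|\di v\lesssim\ve^2 .
\end{align}
Hence $M(v)$ has a limit $M_\infty$. As $v\to\infty$, the metric \eqref{eq:Bondi} and the electric field converge, uniformly for bounded $r$, to those of the Reissner--Nordstr\"om solution with parameters $(M_\infty,Q_\infty)$.
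\end{thm}

\begin{remark}
Theorem \ref{thm:noncrit} applies to every Schwarzschild black hole. If $|q_j|\leq m_j$ for all $j$, it applies to every subextremal black hole. The case $Q\equiv0$, $q_j=0$ is the asymptotic stability of Schwarzschild for the massive Einstein--Dirac system in spherical symmetry.
\end{remark}

\begin{remark}
When $M_0$ is critical, we prove that $M(v)$ stays close to $M_0$ and varies more and more slowly, but we do not prove that it converges. We obtain no pointwise decay rates, and the proof requires $m_j>0$.
\end{remark}

\subsection{Outline of the proof}

There are two main obstacles. First, the Dirac stress-energy tensor violates the null energy condition. Thus $\varpi$ is not monotone, and nothing obvious prevents the black hole from losing its mass. Second, massive waves can be gravitationally bound and return to the black hole again and again, so the $r^p$-weighted estimates for massless fields are not available. The one positive quantity at our disposal is the conserved Dirac current, which has one derivative fewer than the stress-energy tensor. The proof has three steps.

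\subsubsection{Energy estimates}
The current bounds $\chi$ in $L^2$ on ingoing cones. We combine it with the currents of the wave equations satisfied by the two components. For the incoming component we use a weight supported in $r\gtrsim v_0-v$, where $v_0$ is the final time. There the gravitational and electric forces are integrable in time, and the leading bulk term is a square. This gives a uniform $L^2$ bound for $\phi$. For the outgoing component, the red-shift gives $\int_{r\leq R}|\eta|^2\di r\lesssim\ve^2R$. These bounds use no decay in time, and they control the whole geometry except for the single function $M(v)$.

\subsubsection{Integrated local energy decay}
In a region of bounded radius, the flux of the current through $r=r_0$ controls the solution in $L^2_vL^\infty_r$. For large $r$ we construct a current whose symbol is a bounded rational function of $k=iD_L$. Its divergence controls $r^{-2}\varrho$ away from the rest frequencies $k=\pm m$. At $k=\pm m$ positivity comes from the net force, whatever its sign, provided that the mass is close to a noncritical value.

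\subsubsection{Control of the mass}
The last estimate can be started at any time. It shows that once $M(v)$ reaches a given noncritical value, its later total variation is $O(\ve^2)$. Noncritical values on both sides of $M_0$ therefore act as barriers. This closes the argument even if $M_0$ is critical.

\subsection{Related works}

On a fixed Reissner--Nordstr\"om or Kerr--Newman background, time-periodic massive Dirac fields were excluded in \cite{FSYperiodic,FKSY03}. Local decay was proved by Finster--Kamran--Smoller--Yau \cite{FKSY03}, and the rate $t^{-5/6}$ for bounded angular momentum in \cite{FKSY02}. Scattering theories are due to Melnyk \cite{Melnyk} and Daud\'e \cite{Daude}. These works rely on the stationarity of the background. For the massless field on Schwarzschild, Ma--Zhang \cite{MZ} proved sharp decay by energy methods. They bound a nondegenerate energy by combining the conserved current, the wave equations of both components and the red-shift of \cite{DRred}. Section \ref{sec:energy} uses the same three ingredients.

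For the coupled Einstein--Dirac system, the characteristic initial value problem was studied by Zhao--Wu \cite{ZW}. Stability of Minkowski space is due to Chen \cite{Chen} in the massless case and to LeFloch--Ma--Zhang \cite{LMZ} in the massive case. The time-dependent spherically symmetric equations were studied numerically in \cite{VC,ZH}.

The closest earlier result is that of Tresoldi \cite{Tresoldi}. He proves the nonlinear stability of Schwarzschild, with polynomial decay rates, for the spherically symmetric, massless, uncharged Einstein--Dirac system in the lowest angular mode. His argument uses $r^p$-weighted estimates, and he leaves the massive case aside because of its different long time behaviour. We know of no earlier published stability theorem for an asymptotically flat black hole coupled to a massive or to a charged Dirac field.

For matter obeying the dominant energy condition, completeness of null infinity in spherical symmetry follows from monotonicity and an extension principle once a trapped sphere is present \cite{Dafermos}. Convergence to Reissner--Nordstr\"om for a neutral massless scalar field is proved in \cite{DRPrice,LukOh}. For charged massless scalar fields see \cite{VdM,Gajic} and the announcement in \cite{AKU}. For massive Vlasov matter, arbitrarily small static shells can surround a Schwarzschild black hole \cite{Rein,Jabiri}, so the analogue of \eqref{eq:asymp} is false.

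Several ideas below come from scattering theory. The square in Proposition \ref{prop:incoming} is a version of Graf's propagation estimate \cite{Graf}. Proposition \ref{prop:far} is a positive commutator estimate in the sense of Mourre \cite{Mourre}; for the role of a long range force at a threshold, see Fournais--Skibsted \cite{FS}. Proposition \ref{prop:local} is a time-dependent analogue of the ODE comparison at the horizon in \cite{FSY}.

\subsection*{Overview of the paper}
Section \ref{sec:prelim} contains the equations, the basic identities and the bootstrap assumptions. The energy estimates are proved in Section \ref{sec:energy} and the integrated decay estimates in Section \ref{sec:ILED}. Section \ref{sec:global} controls the mass and closes the bootstrap, and Section \ref{sec:asymp} completes the proofs of both theorems. The appendix derives the reduced system.

%%%%%%%%%%%%%%%%%%%%%%%%
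\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Conventions}

The constants $c,C>0$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $M_0$, $Q_0$, $R_0$ and the parameters of the shells, unless stated otherwise. We write $C_R$ for a constant which also depends on $R$. Estimates for the Dirac equation are proved for one shell at a time and then summed.

The derivatives $\p_u$ and $\p_v$ refer to the coordinates $(u,v)$. In the coordinates $(v,r)$ the partial derivatives are written $\dot f$ and $\p_rf$, so that
\[
Lf=\dot f+\lambda\p_rf,\qquad Yf=-N^{-1}\p_rf,\qquad \Omega^2\di u\di v=N\di r\di v .
\]
A \emph{ray} is a curve $u=\mathrm{const}$. We put $\DD_{v_1,v_2}=\DD\cap\{v_1\leq v\leq v_2\}$. Integrals and suprema in $r$ are restricted to $[r_0,\rout(v)]$.

The function $\beta_0=(M_0r-Q_0^2)r^{-3}$ is positive for $r\geq M_0$. Let $c_0=\frac12\min_{[M_0,R_0]}\beta_0$ and $w_*=\max_j|w_j(M_0)|$, and define
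\begin{align}\label{eq:r0}
\iota=\min\Big\{r_+-M_0,\ \frac{c_0}{8w_*^2}\Big\},\qquad r_0=r_+-\iota,\qquad r_1=r_++\iota .
\end{align}
Then $M_0\leq r_0<r_1<R_0$ and $\mu_0(r_0)<0<\mu_0(r_1)$, and $m\leq|w|\leq w_*$ for $r\geq r_0$.

\subsection{The reduced system}

With sums running over the shells, let
\begin{align}\label{eq:tau}
\tau_{uu}=-\sum\Im(\bar\psi_+D_u\psi_+),\quad \tau_{vv}=-\sum\Im(\bar\psi_-D_v\psi_-),\quad \tau_{uv}=\Omega\sum\Re(w\bar\psi_+\psi_-).
\end{align}
The system \eqref{eq:EDM} reduces to \eqref{eq:Dirac} together with
\begin{subequations}\label{eq:system}
\begin{gather}
\p_vQ=\sum q|\psi_-|^2,\qquad \p_uQ=-\sum q|\psi_+|^2,\qquad \p_uA_v-\p_vA_u=-2\Omega^2Qr^{-2},\label{eq:Maxwell}\\
\p_u(r\p_vr)=-\Omega^2(1-Q^2r^{-2})+\tau_{uv},\label{eq:waver}\\
\p_u\p_v\log\Omega=\Omega^2\big(2\varpi r^{-3}-3Q^2r^{-4}\big)-\Omega r^{-2}\sum\Re\big((m+2i\kappa r^{-1})\bar\psi_+\psi_-\big),\label{eq:waveOm}\\
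\p_u(\Omega^{-2}\p_ur)=-r^{-1}\Omega^{-2}\tau_{uu},\qquad \p_v(\Omega^{-2}\p_vr)=-r^{-1}\Omega^{-2}\tau_{vv}.\label{eq:Ray}
\end{gather}
\end{subequations}
In terms of the scalars \eqref{eq:scalars},
\[
\mathfrak t:=\Omega^{-4}\tau_{uu}=-\sum\Im(\overline{w\chi}\,\eta),\qquad \mathfrak p:=\Omega^{-2}\tau_{uv}=\sum|w|^2\Re(\bar\chi\phi),\qquad \tau_{vv}=\sum\Re(\bar\phi\,\xi).
\]
Differentiating $N$ and $\varpi=\frac r2(1+\Omega^{-2}\p_ur\p_vr)+\frac{Q^2}{2r}$ with the help of \eqref{eq:system}, we obtain
\begin{subequations}
\begin{gather}
\p_r(N^{-2})=-\frac{2\mathfrak t}{r},\qquad \p_rQ=N\sum q|w\chi|^2,\qquad \p_r\varpi=\frac12(\mathfrak p+N^2\mu\,\mathfrak t)+\frac Qr\p_rQ,\label{eq:radial}\\
\dot Q=\sum q\big(|\phi|^2-\lambda N|w\chi|^2\big),\qquad \dot\varpi=\frac{\tau_{vv}}{2N}-\frac12\lambda^2N\mathfrak t+\frac Qr\dot Q,\label{eq:flux}\\
K:=Y\beta=2\varpi r^{-3}-3Q^2r^{-4}+O\big(r^{-2}|\phi||\chi|\big).\label{eq:K}
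\end{gather}
\end{subequations}

\subsection{Commuted equations and currents}

Set $\gamma=\beta+w^{-1}Lw$, so that $(L+2\beta)|w|^2=2|w|^2\Re\gamma$. The Dirac equations become
\begin{align}\label{eq:Dirac2}
D_L\chi=-i\phi-\gamma\chi,\qquad D_Y\phi=-i|w|^2\chi .
\end{align}
The first of them is equivalent to $(D_L+\beta)(w\chi)=-iw\phi$. By \eqref{eq:Maxwell},
\begin{align}\label{eq:comm}
D_YD_L=(D_L+2\beta)D_Y+2iqQr^{-2}.
\end{align}
Applying \eqref{eq:comm} to $\phi$ and to $w\chi$ gives the wave equations
\begin{align}
D_Y\xi&=-i|w|^2\phi+|w|^2\bar\gamma\chi-2qQr^{-2}\phi,\label{eq:xi}\\
(D_L+3\beta)\eta&=-|w|^2w\chi-(K+2iqQr^{-2})w\chi-i(Yw)\phi.\label{eq:eta}
\end{align}

A \emph{current} is a pair of functions $(a,b)$, and its divergence is
\[
\Div(a,b)=Ya+(L+2\beta)b=\Omega^{-2}\big(\p_ua+\p_v(\Omega^2b)\big).
\]
We have $\Div(fa,fb)=f\Div(a,b)+aYf+bLf$, and Stokes' theorem reads
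\begin{align}\label{eq:Stokes}
\Big[\int Nb\di r\Big]_{v_1}^{v_2}+\int_{v_1}^{v_2}(a-\lambda Nb)\big|_{r=r_0}\di v=\int_{v_1}^{v_2}a\big|_{\Cout}\di v+\iint_{\DD_{v_1,v_2}}\Div(a,b)\,N\di r\di v .
\end{align}

\begin{lemma}
For each shell,
\begin{subequations}
\begin{align}
\Div\big(|\phi|^2,|w|^2|\chi|^2\big)={}&0,\label{eq:J0}\\
\Div\big(|\xi|^2,|w|^2|\phi|^2\big)={}&2\Re\big[\bar\xi\big(|w|^2\bar\gamma\chi-2qQr^{-2}\phi\big)\big]+2|w|^2|\phi|^2\Re\gamma,\label{eq:Jin}\\
\Div\big(|w|^4|\chi|^2,|\eta|^2\big)={}&-4\beta|\eta|^2+(Y|w|^2)|w\chi|^2\notag\\
&-2\Re\big[\bar\eta\big((K+2iqQr^{-2})w\chi+i(Yw)\phi\big)\big],\label{eq:Jout}\\
L\Im(\bar\chi\phi)={}&|\phi|^2-\Re(\bar\chi\xi)-\Im(\bar\gamma\bar\chi\phi).\label{eq:Lag}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
Expand the left-hand sides with \eqref{eq:Dirac2}, \eqref{eq:xi} and \eqref{eq:eta}. In \eqref{eq:J0} and \eqref{eq:Jin} the leading terms cancel because $\Re(i\bar fg)+\Re(i\bar gf)=0$. In \eqref{eq:Jout} the first term on the right of \eqref{eq:eta} cancels $|w|^2Y|w\chi|^2=2|w|^2\Re(\overline{w\chi}\,\eta)$.
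\end{proof}

\subsection{Local existence and the bootstrap assumptions}

When $\lambda<0$ on $r=r_0$, the region $\DD_{0,T}$ has the form $\{0\leq v\leq T,\ 0\leq u\leq U(v)\}$ with $U$ strictly decreasing. It therefore contains the past of each of its points.

\begin{lemma}\label{lem:local}
A smooth solution on $\DD_{0,T}$, $T\geq0$, with $\lambda<0$ on $r=r_0$ extends to $\DD_{0,T'}$ for some $T'>T$, uniquely up to gauge. Suppose that a solution is given on $\DD_{0,T}$ for all $T<T_*<\infty$, that $\lambda\leq-c$ on $r=r_0$, and that $N^{\pm1}$, $\lambda$, $\beta$, $Q$, $\phi$, $\chi$ are bounded. Then it extends smoothly to $\DD_{0,T_*}$.
\end{lemma}

\begin{proof}
In the gauge $A_v=0$, the evolution equations form a semilinear system
\[
\p_vV=\mathcal N_1(V,W),\qquad \p_uW=\mathcal N_2(V,W),
\]
where $V=(\psi_+,\log\Omega,r,\p_ur,Q,A_u)$, $W=(\psi_-,\lambda,\beta)$, and the $\mathcal N_i$ are smooth for $r>0$. If $V$ is uniformly close to its values on $v=T$, the ODE for $W$ is solvable on all of $[0,U(T)]$. Hence the contraction principle gives a solution on a strip $[0,U(T)]\times[T,T']$.

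The three remaining equations propagate from the data. For the equation for $\p_uQ$ this follows from \eqref{eq:J0}. Next, \eqref{eq:Dirac} gives
\[
\p_u\tau_{vv}+\Omega^2\p_v(\Omega^{-2}\tau_{uv})=2\Omega\lambda\sum\Re(w'\bar\psi_+\psi_-)-2\Omega^2r^{-2}Q\p_vQ .
\]
With \eqref{eq:waver} and \eqref{eq:waveOm} this yields $\p_u(r\p_v\lambda-2r\beta\lambda+\tau_{vv})=0$, which propagates the second equation in \eqref{eq:Ray}. The first is treated symmetrically.

Under the hypotheses of the second statement, $V$ and $W$ are bounded. Gr\"onwall's inequality then bounds all their derivatives, and the solution extends to $v=T_*$.
\end{proof}

Let $\delta_0>0$ be a small constant, to be fixed in Proposition \ref{prop:charge}. From now until Section \ref{sec:close} we assume that $\mathbf I\leq\ve^2\leq\delta_0$ and that the solution exists on $\DD_{0,T}$ and satisfies there
\begin{align}\label{eq:boot}
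r^{-\frac12}\big(|\varpi-M_0|+|\chi|^2\big)+r^{\frac12}|N-1|+|Q-Q_0|+|\phi|^2\leq\delta_0 .
\end{align}
No constant will depend on $T$.

On $\Cout$ we have $\lambda\geq\frac12$, hence $\rout(v)\geq R_0+\frac v2$. Sobolev's inequality gives $|\phi|\lesssim\ve$ there. On $\Cin$ we integrate \eqref{eq:radial} and \eqref{eq:Dirac2} from the corner, in the order $N$, $Q$, $\phi$, $\varpi$, and apply Sobolev's inequality to $\chi$. This gives
\begin{align}\label{eq:initial}
|N-1|+|Q-Q_0|+|\varpi-M_0|+\varrho\lesssim\ve^2\qquad\text{on }\Cin .
\end{align}
So \eqref{eq:boot} holds for $T=0$ if $\ve$ is small.

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Energy estimates}\label{sec:energy}
%%%%%%%%%%%%%%%%%%%%%%%%

In this section we improve every part of \eqref{eq:boot} except the bound on $M(v)$. Condition \eqref{eq:noncritical} plays no role here.

\subsection{The conservation law and the geometry}

\begin{prop}\label{prop:charge}
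If $\delta_0$ is small enough, then $\frac12\leq N\leq2$ and $|\lambda-\mu_0|\lesssim\delta_0r^{-\frac12}$ in $\DD_{0,T}$, and
\begin{gather}
\lambda\leq-c\ \text{ for }r=r_0,\qquad \lambda\geq c\ \text{ for }r\geq r_1,\qquad \lambda\geq\tfrac12\ \text{ for }r\geq R_0,\label{eq:lambda}\\
\sup_{v\leq T}\int|\chi|^2\di r+\int_0^T\varrho(v,r_0)\di v+\sup_{\DD_{0,T}}|Q-Q_0|\lesssim\ve^2,\label{eq:charge}\\
|\beta|+|\gamma|+|K|\lesssim r^{-\frac32},\qquad \beta\geq c_0\ \text{ for }r\leq R_0.\label{eq:beta}
\end{gather}
\end{prop}

\begin{proof}
The bounds for $N$ and $\lambda=N\mu$ follow from \eqref{eq:boot}, since $\mu_0\geq\frac34$ for $r\geq R_0$. Apply \eqref{eq:Stokes} to the current \eqref{eq:J0}. As $\lambda\leq-c$ on $r=r_0$, this bounds the first two terms in \eqref{eq:charge}. The third is bounded by integrating $\p_rQ$ from $\Cout$.

By \eqref{eq:K} and \eqref{eq:boot}, $|K|\lesssim r^{-7/4}$ and
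\[
|\p_r(\beta-\beta_0)|=\big|NK-2M_0r^{-3}+3Q_0^2r^{-4}\big|\lesssim\delta_0r^{-\frac52}+\delta_0^{\frac12}r^{-2}|\chi| .
\]
We integrate from $\Cout$, using the Cauchy--Schwarz inequality and \eqref{eq:charge} for the last term. The result is $|\beta-\beta_0|\lesssim\delta_0r^{-3/2}$. Since $|Lw|\lesssim r^{-2}$, this proves \eqref{eq:beta}.
\end{proof}

\subsection{A uniform bound for the incoming component}

On an ingoing cone the conservation law controls only $\chi$. The next estimate supplies the other component.

\begin{prop}\label{prop:incoming}
We have
\begin{align}\label{eq:incoming}
\sup_{v\leq T}\int\varrho\di r+\sup_{\DD_{0,T}}|\phi|^2\lesssim\ve^2 .
\end{align}
\end{prop}

\begin{proof}
Let $B=\sup_{v\leq T}\int|\phi|^2\di r$, which is finite because $\DD_{0,T}$ is compact. By \eqref{eq:Dirac2}, $|\p_r|\phi|^2|\lesssim|\phi||\chi|$. Integrating from $\Cout$ gives
\begin{align}\label{eq:supphi}
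|\phi|^2\lesssim\ve^2+\ve B^{\frac12}.
\end{align}
It therefore suffices to prove $B\lesssim\ve^2$.

Fix $v_0\leq T$ and $R_1\geq R_0$; the constants below depend on neither. For $v\leq v_0$ put
\[
s=R_1+v_0-v,\qquad y=r/s,\qquad h(y)=m^2(1+y).
\]
Then $Yy=-(Ns)^{-1}$ and $Ly=(\lambda+y)/s$. Let $F(y)$ be smooth and nondecreasing, with $F=0$ for $y\leq1$ and $F=1$ for $y\geq2$. Let $G(y)=\int_0^yhF'$, which is bounded. Consider the current
\[
a=F|\xi|^2-G|\phi|^2,\qquad b=|w|^2\big(F|\phi|^2-G|\chi|^2\big)-2s^{-1}hF'\Im(\bar\chi\phi).
\]
It vanishes for $r\leq s$, and so on $\Cin$ and on $r=r_0$.

On the support of $F'$ we have $s\leq r\leq2s$. Hence \eqref{eq:J0}, \eqref{eq:Jin}, \eqref{eq:Lag} and \eqref{eq:beta} give
\[
\Div(a,b)=s^{-1}F'\,\mathcal B+O\big(r^{-\frac32}(F|\xi|\varrho^{\frac12}+\varrho)\big),
\]
where
\[
\mathcal B=-N^{-1}\big(|\xi|^2-h|\phi|^2\big)+(\lambda+y)|w|^2\big(|\phi|^2-h|\chi|^2\big)-2h\big(|\phi|^2-\Re(\bar\chi\xi)\big).
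\]
For $1\leq y\leq 2$ we have $N=1+O(r^{-1/2})$ and $(\lambda+y)|w|^2=h+O(r^{-1/2})$. The $|\phi|^2$ terms thus cancel to leading order, and
\[
\mathcal B=-N^{-1}|\xi-Nh\chi|^2+O(r^{-\frac12}\varrho).
\]

To absorb the error containing $\xi$, multiply the current by $f=\exp(-r^{-1/2})$. This weight satisfies $f\sim1$, $Yf\leq-cr^{-3/2}$ and $|Lf|\lesssim r^{-3/2}$. For $r\geq s$ we obtain
\[
\Div(fa,fb)\leq r^{-\frac32}\big(-cF|\xi|^2+CF|\xi|\varrho^{\frac12}+C\varrho\big)\leq Cs^{-\frac32}\varrho .
\]
Now apply \eqref{eq:Stokes} on $\DD_{0,v_0}$. Using \eqref{eq:data}, \eqref{eq:charge} and $\int_0^{v_0}s^{-3/2}\di v\leq2R_1^{-1/2}$, we find
\[
\int_{r\geq2R_1}|\phi|^2(v_0,r)\di r\lesssim\ve^2+\ve B^{\frac12}+R_1^{-\frac12}B .
\]
The region $r\leq2R_1$ is covered by \eqref{eq:supphi}. Taking the supremum over $v_0$ gives
\[
B\lesssim R_1\big(\ve^2+\ve B^{\frac12}\big)+R_1^{-\frac12}B .
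\]
For $R_1$ large this implies $B\lesssim\ve^2$.
\end{proof}

\subsection{First order estimates}

We will use the first order estimates with two different bounds on the forces, so we state them for a general profile.

\begin{definition}
Let $0\leq v_1\leq v_2\leq T$, and let $S\geq0$ be a smooth function on $[v_1,v_2]$ with $0\leq\dot S\leq1$. Define
\[
\ff=r^{-2}+(r+S)^{-\frac32},\qquad p=r^{-1}+2(r+S)^{-\frac12},
\]
so that $\p_rp=-\ff$ and $-\ff\leq\dot p\leq0$. For $0<R\leq\infty$, define
\[
E_R(v)=\int e^{-r/R}|\eta|^2(v,r)\di r .
\]
\end{definition}

\begin{prop}\label{prop:first}
There is a constant $R_2\geq R_0$ with the following property. Suppose that
\begin{align}\label{eq:H}
|\beta|+|K|\leq C_1\ff\qquad\text{in }\DD_{v_1,v_2}.
\end{align}
Then, for $R_2\leq R\leq\infty$, and with constants depending on $C_1$ but not on $R$,
\begin{gather}
E_R(v_2)\lesssim e^{-\frac{v_2-v_1}{2R}}E_R(v_1)+\ve^2+\iint_{\DD_{v_1,v_2}}e^{-\frac{v_2-v}{2R}}\,\ff\varrho\di r\di v,\label{eq:ER}\\
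\int_{v_1}^{v_2}\big(|\xi|^2+|\eta|^2\big)(v,r_0)\di v\lesssim E_{R_2}(v_1)+\ve^2+\iint_{\DD_{v_1,v_2}}\ff\varrho\di r\di v.\label{eq:innerflux}
\end{gather}
\end{prop}

\begin{proof}
Multiply the current in \eqref{eq:Jout} by the Lipschitz weight
\[
f=\exp\Big(-\frac rR-\frac{v_2-v}{2R}+(8C_1+2)\,p\big(v,\max\{r,R_0\}\big)\Big).
\]
For $r>R_0$ we have $\lambda\geq\frac12$. Hence $L\log f\leq-(4C_1+1)\ff$, and $Lf-4\beta f\leq-\ff f$. For $r<R_0$ we have $L\log f\leq(\frac12+|\lambda|)/R$. Choose $R_2$ so that this is at most $c_0$ for $R\geq R_2$. Then \eqref{eq:beta} gives $Lf-4\beta f\leq-3c_0f$, which is the red-shift. In both regions $|Yf|\lesssim(R^{-1}+\ff)f$. Consequently,
\begin{align}\label{eq:divout}
\Div\big(f|w|^4|\chi|^2,f|\eta|^2\big)&\leq f\ff\big(-c|\eta|^2+C|\eta|\varrho^{\frac12}+C\varrho\big)+CR^{-1}f|\chi|^2\notag\\
&\leq Cf\ff\varrho+CR^{-1}f|\chi|^2 .
\end{align}
In \eqref{eq:Stokes}, the term on $r=r_0$ is at least $c\int f|\eta|^2\di v$, and the term on $\Cout$ is $O(\ve^2)$. The integral of $R^{-1}f|\chi|^2$ is $O(\ve^2)$ by \eqref{eq:charge} and the exponential factor in $v$. This proves \eqref{eq:ER}.

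Next take $R=R_2$ and omit the factor $\exp(-\frac{v_2-v}{2R})$ from $f$. This only decreases $L\log f$, so \eqref{eq:divout} still holds. Its right-hand side is now $O(\ff\varrho)$, since $e^{-r/R_2}\lesssim\ff$. This proves the bound for $\eta$ in \eqref{eq:innerflux}.

For $\xi$, multiply the current in \eqref{eq:Jin} by $f=e^{-p}$. We have $Yf=-N^{-1}\ff f$ and $|Lf|+|\gamma|\lesssim\ff$, so
\[
\Div\big(f|\xi|^2,f|w|^2|\phi|^2\big)\leq\ff\big(-c|\xi|^2+C|\xi|\varrho^{\frac12}+C\varrho\big)\leq C\ff\varrho .
\]
The boundary terms on $\Cout$ and on $v=v_1$ are $O(\ve^2)$ by \eqref{eq:data} and \eqref{eq:incoming}. The term on $v=v_2$ is nonnegative.
\end{proof}

\begin{cor}\label{cor:Morrey}
For $v\leq T$ and $R_2\leq R\leq\infty$,
\begin{gather}
E_R(v)\lesssim\ve^2R,\label{eq:Morrey}\\
\sup_{r\leq R}\big(|\varpi-M(v)|+|\chi|^2\big)\lesssim\ve^2+\ve E_R(v)^{\frac12}.\label{eq:osc}
\end{gather}
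The estimate \eqref{eq:orbital} holds in $\DD_{0,T}$. If \eqref{eq:H} holds, then
\begin{align}\label{eq:massflux}
\int_{v_1}^{v_2}|\dot M|\di v\lesssim\Big(\int_{v_1}^{v_2}\varrho(v,r_0)\di v\Big)^{\frac12}\Big(\ve^2+\iint_{\DD_{v_1,v_2}}\ff\varrho\di r\di v\Big)^{\frac12}.
\end{align}
\end{cor}

\begin{proof}
By \eqref{eq:beta}, the hypothesis \eqref{eq:H} always holds with $S=0$. Thus \eqref{eq:ER} with $v_1=0$, together with \eqref{eq:incoming}, gives \eqref{eq:Morrey}.

By \eqref{eq:radial} and the definition of $\eta$,
\begin{align}\label{eq:radialbound}
|\p_r\varpi|+\big|\p_r|w\chi|^2\big|\lesssim\varrho+|\chi||\eta|,\qquad |\p_rN|\lesssim r^{-1}|\chi||\eta| .
\end{align}
By \eqref{eq:charge}, $|\chi|\lesssim\ve$ at some point of $[r_0,R_0]$. Integrating \eqref{eq:radialbound} therefore proves \eqref{eq:osc}. Integrating $\p_rN$ from $\Cout$ over dyadic intervals gives
\[
|N-1|\lesssim\ve^2\rout^{-1}+\sum_{n\geq0}(2^nr)^{-1}\cdot\ve\cdot\ve(2^nr)^{\frac12}\lesssim\ve^2r^{-\frac12}.
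\]
These bounds, \eqref{eq:charge} and \eqref{eq:incoming} yield \eqref{eq:orbital}.

Finally, \eqref{eq:flux} shows that $|\dot M|\lesssim\varrho^{1/2}(\varrho^{1/2}+|\xi|+|\eta|)$, evaluated at $r=r_0$. So \eqref{eq:massflux} follows from \eqref{eq:charge}, \eqref{eq:innerflux} and \eqref{eq:Morrey}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Integrated local energy decay estimates}\label{sec:ILED}
%%%%%%%%%%%%%%%%%%%%%%%%

By \eqref{eq:massflux}, the variation of the mass is controlled by a spacetime integral of $\varrho$. We estimate this integral first for bounded $r$ and then for large $r$.

\subsection{Regions of bounded radius}

\begin{prop}\label{prop:local}
For every $R\geq r_1$,
\begin{align}\label{eq:localdecay}
\int_0^T\sup_{r\leq R}\varrho(v,r)\di v\leq C_R\ve^2 .
\end{align}
\end{prop}

\begin{proof}
Fix a shell. For $r_1\leq\rho\leq R$ let
\[
\phi_\rho(v)=\sup_{r\leq\rho}|\phi(v,r)|,\qquad \chi_\rho(v)=\sup_{r\leq\rho}|w\chi(v,r)|,
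\]
and let $\|\cdot\|$ be the norm of $L^2(0,T)$.

By \eqref{eq:lambda}, a ray followed backwards from a point with $r\leq\rho$ stays in $\{r_0\leq r\leq\rho\}$ and reaches $\Cin$. It spends a $v$-time at most $2R$ in $\{r\geq R_0\}$, and $\beta\geq c_0$ on the rest of it. Integrating $(D_L+\beta)(w\chi)=-iw\phi$ along the ray and using \eqref{eq:initial}, we get
\begin{align}\label{eq:conv}
\chi_\rho(v)\leq A_\rho\Big(C\ve e^{-c_0v}+w_*\int_0^ve^{-c_0(v-v')}\phi_\rho(v')\di v'\Big),
\end{align}
with $A_\rho=1$ for $\rho\leq R_0$ and $A_\rho\leq C_R$ in general. Young's inequality gives
\begin{align}\label{eq:chiphi}
\|\chi_\rho\|\leq A_\rho\big(C\ve+c_0^{-1}w_*\|\phi_\rho\|\big).
\end{align}

On the other hand, $|\p_r|\phi||\leq2w_*|w\chi|$ by \eqref{eq:Dirac2}. We integrate from $r_0$, where \eqref{eq:charge} controls $\phi$, and find
\[
\|\phi_\rho\|\leq C\ve+4\iota w_*\|\chi_{r_1}\|+2w_*\int_{r_1}^\rho\|\chi_{\rho'}\|\di\rho' .
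\]
Take first $\rho=r_1$. Since $4\iota w_*^2/c_0\leq\frac12$ by \eqref{eq:r0}, the last two inequalities give $\|\phi_{r_1}\|+\|\chi_{r_1}\|\lesssim\ve$. For $\rho>r_1$, insert \eqref{eq:chiphi} into the integral and apply Gr\"onwall's inequality in $\rho$.
\end{proof}

\subsection{The region of large radius}

Fix a noncritical $M'\in[\frac12M_0,2M_0]$, and let $0\leq v_1\leq v_2\leq T$. From now on, unless stated otherwise, we take
\begin{align}\label{eq:S}
S(v)=R_2+(1+v-v_1)^{\frac34}.
\end{align}
This function grows sublinearly, and $S^{-3/2}$ is integrable on $[v_1,\infty)$. For a number $\delta'\in[\ve^2,1]$, consider the assumption
\begin{align}\label{eq:A}
|\varpi-M'|+|\chi|^2\leq\delta'\qquad\text{in }\DD_{v_1,v_2}\cap\{r\leq S(v)\}.
\end{align}

\begin{lemma}\label{lem:coeff}
If \eqref{eq:A} holds, then \eqref{eq:H} holds with $C_1\lesssim1$. Moreover, with $\gamma_*=M'-i\kappa/m$,
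\begin{align}\label{eq:gammastar}
|\gamma-\gamma_*r^{-2}|\lesssim\big(\delta'+r^{-\frac12}\big)r^{-2}+(r+S)^{-\frac32}\qquad\text{in }\DD_{v_1,v_2}.
\end{align}
\end{lemma}

\begin{proof}
For $r\leq S$ we have $|K|\lesssim r^{-2}$ by \eqref{eq:K} and \eqref{eq:A}. For $r\geq S$ we have $|K|\lesssim(r+S)^{-3/2}$ by \eqref{eq:beta}. Next,
\[
\big|\p_r(\beta-M'r^{-2})\big|\lesssim r^{-3}|\varpi-M'|+r^{-\frac72}+r^{-2}\varrho .
\]
We integrate this from $\Cout$. The boundary value is $O(\rout^{-2})=O((r+S)^{-3/2})$, because $S\lesssim\rout$. For the first term we use \eqref{eq:A} where $r\leq S$, and $|\varpi-M'|\lesssim r^{1/2}$ where $r\geq S$. For the last term we use \eqref{eq:incoming}. This bounds $|\beta-M'r^{-2}|$ by the right-hand side of \eqref{eq:gammastar}, and \eqref{eq:H} follows. Finally, $w^{-1}Lw=-i\kappa m^{-1}r^{-2}+O(r^{-5/2})$.
\end{proof}

\begin{prop}\label{prop:far}
There are constants $\delta',C'>0$, depending on $M'$, such that if $\ve^2\leq\delta'$ and \eqref{eq:A} holds, then
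\begin{align}\label{eq:far}
\iint_{\DD_{v_1,v_2}}\ff\varrho\di r\di v\leq C'\ve^2 .
\end{align}
\end{prop}

\begin{proof}
By \eqref{eq:incoming}, the integral of $S^{-3/2}\varrho$ is $O(\ve^2)$, so it suffices to estimate $r^{-2}\varrho$. For the same reason we may assume $v_2-v_1>2$. Fix a shell. Let $R\geq R_0$ be large, and put
\[
\vartheta=\delta'+R^{-\frac12},\qquad \ell=2m .
\]
In this proof, implicit constants may depend on $M'$ but not on $R$ or $\delta'$.

\smallskip
\emph{Step 1: localization.} Let $\theta=\theta_1(r)\theta_2(v)$, where the $\theta_i$ are smooth, take values in $[0,1]$ and satisfy $|\theta_i'|\leq2$. We require $\theta_1=0$ for $r\leq R$ and $\theta_1=1$ for $r\geq R+1$. We require $\theta_2\in C_c^\infty((v_1,v_2))$ and $\theta_2=1$ on $[v_1+1,v_2-1]$. The functions $X=\theta\chi$ and $\Phi=\theta\phi$ solve
\begin{align}\label{eq:localized}
D_LX=-i\Phi-\gamma X+s_1,\qquad D_Y\Phi=-i|w|^2X+s_2,
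\end{align}
with $s_1=(L\theta)\chi$ and $s_2=(Y\theta)\phi$. For $n\in\{1,2,\infty\}$, let $\|f\|_n$ be the $L^n(v_1,v_2)$ norm of
\[
v\mapsto\Big(\int|f|^2N\di r\Big)^{\frac12}=\Big(\int|f|^2\Omega^2\di u\Big)^{\frac12}.
\]
In view of \eqref{eq:incoming} and \eqref{eq:localdecay}, it is enough to bound
\[
I=\|r^{-1}X\|_2^2+\|r^{-1}\Phi\|_2^2 .
\]

All functions in the rest of the proof are supported in $r\geq R$. We call $g$ \emph{controlled} if
\[
\|r^{-1}g\|_2\lesssim I^{\frac12}\qquad\text{and}\qquad\|g\|_\infty\lesssim\ve .
\]
We call $f$ \emph{negligible} if $f=f_1+f_2$ with
\[
\|rf_1\|_2\lesssim\vartheta I^{\frac12}+C_R\ve\qquad\text{and}\qquad\|f_2\|_1\lesssim\ve .
\]
The product of a controlled function and a negligible function has integral $O(\Err)$, where
\[
\Err=\vartheta I+C_R\big(\ve I^{\frac12}+\ve^2\big).
\]
The functions $X$ and $\Phi$ are controlled by \eqref{eq:incoming}. The sources $s_1$ and $s_2$ are negligible: we use \eqref{eq:localdecay} for the terms containing $\theta_1'$ and \eqref{eq:incoming} for the term containing $\theta_2'$. A controlled function multiplied by $O(\vartheta r^{-2}+S^{-3/2})$ is negligible.

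Suppose that $(D_L+\ell+c'\beta)g=f$, with $c'\in\{0,2\}$ and $g=0$ on $v=v_1$. Since $r$ increases along rays in $r\geq R_0$, the function $g$ is again supported in $r\geq R$. There $|\beta|+|L\log(r^\alpha\Omega)|\lesssim R^{-1}$ for $|\alpha|\leq1$. For $R$ large, therefore,
\begin{align}\label{eq:resolvent}
|r^\alpha\Omega g|(u,v)\leq\int_{v_1}^ve^{-\frac\ell2(v-v')}|r^\alpha\Omega f|(u,v')\di v' .
\end{align}
Minkowski's and Young's inequalities give $\|r^\alpha g\|_n\lesssim\|r^\alpha f\|_n$. In particular, the map $f\mapsto g$ preserves both classes.

\smallskip
\emph{Step 2: a nonlocal current.} Define $\zeta$, $\sigma$ and $z$ by
\[
(D_L+\ell)\zeta=\Phi,\quad \zeta|_{v=v_1}=0,\qquad \sigma=|w|^2(X+i\zeta),\qquad z=D_Y\zeta+i\ell^{-1}\sigma .
\]
Then $\zeta$ and $\sigma$ are controlled, and $z=0$ on $v=v_1$. From \eqref{eq:localized} and \eqref{eq:comm},
\begin{align*}
(D_L+\ell+2\beta)\sigma&=|w|^2\big(\ell X+\bar\gamma X+2i\zeta\Re\gamma+s_1\big),\\
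(D_L+\ell+2\beta)D_Y\zeta&=-i|w|^2X-2iqQr^{-2}\zeta+s_2 .
\end{align*}
In the combination $z$ the terms without decay cancel:
\begin{align}\label{eq:z}
(D_L+\ell+2\beta)z=i\ell^{-1}|w|^2\big(\bar\gamma X+2i\zeta\Re\gamma+s_1\big)-2iqQr^{-2}\zeta+s_2 .
\end{align}
The same equations give
\begin{align*}
Y(\bar\Phi\zeta)&=i|w|^2\bar X\zeta-i\ell^{-1}\bar\Phi\sigma+\bar\Phi z+\bar s_2\zeta,\\
(L+2\beta)(\bar X\sigma)&=-i\ell|w|^2\bar X\zeta+i\bar\Phi\sigma+i\gamma|w|^2\bar X\zeta+\bar s_1\sigma+|w|^2\bar Xs_1 .
\end{align*}
Hence the complex current $\JJ=(\bar\Phi\zeta,\ \ell^{-1}\bar X\sigma)$ satisfies
\begin{align}\label{eq:divJ}
\Div\JJ=\bar\Phi z+i\ell^{-1}\gamma|w|^2\bar X\zeta+\bar s_2\zeta+\ell^{-1}\big(\bar s_1\sigma+|w|^2\bar Xs_1\big).
\end{align}

For $r\geq R$, each of $|w|^2-m^2$, $Q-Q_0$, $N-1$ and $\lambda-1$ is $O(\vartheta)$. Together with \eqref{eq:gammastar}, this shows that the right-hand side of \eqref{eq:z} equals $r^{-2}H$ up to a negligible function, where
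\[
H=i\ell^{-1}m^2\bar\gamma_*X-\big(2\ell^{-1}m^2M'+2iqQ_0\big)\zeta .
\]
Let $z_*$ solve $(D_L+\ell+2\beta)z_*=r^{-2}H$ with zero data on $v=v_1$. Then $z-z_*$ is negligible and $\|rz_*\|_2\lesssim I^{1/2}$. We conclude that
\begin{align}\label{eq:divJ2}
\iint\Div\JJ\,\Omega^2\di u\di v=\iint\big(\bar\Phi z_*+i\ell^{-1}m^2\gamma_*r^{-2}\bar X\zeta\big)\Omega^2\di u\di v+O(\Err).
\end{align}

\smallskip
\emph{Step 3: Fourier analysis along rays.} Choose the gauge $A_v=0$ and set $k=i\p_v$. Let $Z=\Omega r^{-1}X$, extended by zero. On each ray $Z$ is a smooth function of $v$ with compact support in $(v_1,v_2)$. The operator $(\ell-ik)^{-1}$ is convolution with $e^{-\ell v}\mathbf 1_{v>0}$. It is bounded on $L^2$, and its values for $v\leq v_2$ depend only on the input for $v\leq v_2$.

Write $f\approx g$ if the $L^2(\mathrm du\,\mathrm dv)$ norm of $f-g$ over $v_1\leq v\leq v_2$ is $O(\vartheta I^{1/2}+C_R\ve)$. Commuting the weights $\Omega r^{\pm1}$ through $\p_v$ produces coefficients of size $O(R^{-1})$, and $|\beta|+|\gamma|\lesssim R^{-1}$. Also $\|r^{-1}s_1\|_2\leq C_R\ve$. Thus \eqref{eq:localized} and the definitions of $\zeta$, $\sigma$ and $z_*$ give in turn
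\begin{align}\label{eq:symbols}
\frac\Omega r\Phi\approx kZ,\qquad \frac\Omega r\zeta\approx\frac{k}{\ell-ik}Z,\qquad \frac\Omega r\sigma\approx\frac{m^2\ell}{\ell-ik}Z,\qquad \Omega rz_*\approx\frac1{\ell-ik}\Big(\frac\Omega rH\Big).
\end{align}
For a Fourier multiplier $P(k)$, write $\langle P\rangle=\int\!\int_{\mathbb R}\bar Z\,P(k)Z\di v\di u$. We insert \eqref{eq:symbols} into \eqref{eq:divJ2}. Every resulting product has a factor $\bar Z$ or $\overline{kZ}$, so the $v$-integral may be extended to $\mathbb R$. We obtain
\begin{align}\label{eq:P1est}
\iint\Div\JJ\,\Omega^2\di u\di v=\langle P_1\rangle+O(\Err),
\end{align}
where, using $\gamma_*+\bar\gamma_*=2M'$,
\begin{align}\label{eq:P1}
P_1(k)=\frac{k}{\ell-ik}\Big[\frac{2im^2M'}{\ell}-\Big(\frac{2m^2M'}{\ell}+2iqQ_0\Big)\frac{k}{\ell-ik}\Big]=\frac{2ik\,(m^2M'-qQ_0k)}{(\ell-ik)^2}.
\end{align}

We need one more current. Let
\[
(a,b)=\big(|\Phi|^2,|w|^2|X|^2\big)-\ell^{-1}(\ell^2+m^2)\Re\JJ,\qquad \JJ'=r^{-1}(a,b).
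\]
Then
\[
\Div\JJ'=r^{-1}\Div(a,b)+r^{-2}(N^{-1}a-\lambda b).
\]
We have $\Div(|\Phi|^2,|w|^2|X|^2)=2\Re(\bar\Phi s_2+|w|^2\bar Xs_1)$. By this identity, \eqref{eq:divJ} and $r^{-1}\leq R^{-1}$, the integral of $r^{-1}\Div(a,b)$ is $O(\Err)$. By \eqref{eq:symbols}, the terms $r^{-2}a$ and $r^{-2}b$ correspond to the multipliers $k^2\Pi(k)$ and $m^2\Pi(k)$, where
\[
\Pi(k)=1-\frac{\ell^2+m^2}{\ell}\Re\frac1{\ell-ik}=\frac{k^2-m^2}{k^2+\ell^2}.
\]
Therefore
\begin{align}\label{eq:P2est}
\iint\Div\JJ'\,\Omega^2\di u\di v=\langle P_2\rangle+O(\Err),\qquad P_2(k)=\frac{(k^2-m^2)^2}{k^2+\ell^2}.
\end{align}

\smallskip
\emph{Step 4: positivity.} The multiplier $P_2$ is nonnegative and vanishes only at $k=\pm m$. At these points, since $\ell=2m$,
\[
P_1(\pm m)=\pm\frac{2i\,(mM'\mp qQ_0)}{3\mp4i}.
\]
Both numbers are nonzero by \eqref{eq:noncritical}. Their ratio is a real multiple of $(3+4i)/(3-4i)$, so they are linearly independent over $\mathbb R$. We can thus choose $\Lambda_1\in\mathbb C$ with $\Re(\Lambda_1P_1(\pm m))=1$. As $P_1$ is bounded and continuous, there is then a $\Lambda_2>0$ such that
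\[
\Re\big(\Lambda_1P_1(k)\big)+\Lambda_2P_2(k)\gtrsim1+k^2\qquad\text{for all }k\in\mathbb R .
\]

Apply \eqref{eq:Stokes} to $\Re(\Lambda_1\JJ)+\Lambda_2\JJ'$. This current vanishes on $v=v_1$, on $v=v_2$ and on $r=r_0$. Its flux through $\Cout$ is $O(\ve^2)$, because $\|\zeta\|_{L^2(\Cout)}\leq\ell^{-1}\|\phi\|_{L^2(\Cout)}$. Plancherel's theorem, \eqref{eq:P1est} and \eqref{eq:P2est} give
\[
I\lesssim\langle1+k^2\rangle+\Err\lesssim\vartheta I+C_R\big(\ve I^{\frac12}+\ve^2\big).
\]
We now fix $\delta'$ small and $R$ large, for all shells at once. Since $I$ is finite, $I\leq C_R\ve^2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Control of the mass and global existence}\label{sec:global}
%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Noncritical masses as barriers}

\begin{prop}\label{prop:barrier}
Let $M'\in[\frac12M_0,2M_0]$ be noncritical, and let $\delta'$ be given by Proposition \ref{prop:far}. There is an $\ve'>0$, depending on $M'$, with the following property. If $\ve\leq\ve'$ and $|M(v_1)-M'|\leq\frac14\delta'$ for some $v_1\in[0,T]$, then \eqref{eq:A} holds with $v_2=T$, and
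\begin{align}\label{eq:barrier}
\int_{v_1}^T|\dot M|\di v+\iint_{\DD_{v_1,T}}\ff\varrho\di r\di v\lesssim_{M'}\ve^2 .
\end{align}
\end{prop}

\begin{proof}
By \eqref{eq:Morrey} and \eqref{eq:osc} with $R=S(v_1)=R_2+1$, the assumption \eqref{eq:A} holds for $v_2=v_1$ if $\ve$ is small.

Suppose that it holds for some $v_2\in[v_1,T]$. Lemma \ref{lem:coeff}, Proposition \ref{prop:far}, \eqref{eq:massflux} and \eqref{eq:charge} then give \eqref{eq:barrier} with $v_2$ in place of $T$. For $v\in[v_1,v_2]$, apply \eqref{eq:ER} on $[v_1,v]$ with $R=S(v)$, and bound the initial term by \eqref{eq:Morrey}:
\[
E_{S(v)}(v)\lesssim_{M'}\ve^2S(v)\exp\Big(-\frac{v-v_1}{2S(v)}\Big)+\ve^2\lesssim\ve^2 .
\]
The last step uses \eqref{eq:S}. By \eqref{eq:osc}, for $r\leq S(v)$ and $\ve$ small,
\[
|\varpi-M'|+|\chi|^2\leq\tfrac14\delta'+C_{M'}\ve^2\leq\tfrac12\delta' .
\]
This improves \eqref{eq:A}. By continuity, \eqref{eq:A} holds up to $v_2=T$.
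\end{proof}

\subsection{Closing the bootstrap}\label{sec:close}

We prove global existence and part (1) of Theorem \ref{thm:main}. We may assume that $\delta\leq\min\{M_0,\frac14\delta_0r_0^{1/2}\}$. Since only finitely many values are critical, we can choose noncritical $M_\pm$ with
\[
M_0-\tfrac12\delta<M_-<M_0<M_+<M_0+\tfrac12\delta .
\]
Let $\ve$ be small, depending on $M_\pm$. By \eqref{eq:initial}, $M(0)\in(M_-,M_+)$.

Assume \eqref{eq:boot} on $\DD_{0,T}$. Either $M(v)$ stays in $(M_-,M_+)$ on $[0,T]$, or it equals one of $M_\pm$ at a first time $v_1$. In the second case Proposition \ref{prop:barrier} gives $|M(v)-M(v_1)|\leq\frac12\delta$ for $v\in[v_1,T]$. In both cases
\[
|M(v)-M_0|\leq\delta\qquad\text{for }0\leq v\leq T .
\]
Corollary \ref{cor:Morrey} gives \eqref{eq:orbital} in $\DD_{0,T}$. Together these improve \eqref{eq:boot}, with $\frac12\delta_0$ in place of $\delta_0$.

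Consider the set of $T$ for which the solution exists on $\DD_{0,T}$ and satisfies \eqref{eq:boot}. It contains $0$. By the improvement just proved, Lemma \ref{lem:local} and Proposition \ref{prop:charge}, it is open and closed in $[0,\infty)$. Hence the solution exists on $\DD$, and all the preceding estimates hold for every $T$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Asymptotic stability}\label{sec:asymp}
%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The event horizon}

We prove part (2) of Theorem \ref{thm:main}. By \eqref{eq:lambda}, a ray which enters $\{r>r_1\}$ stays there and has $r\to\infty$. Since $\p_ur<0$, these rays are those with $u$ in an interval $[0,u_{\mathcal H})$. The rays which reach $r=r_0$ are those with $u>u_*:=\inf_vU(v)$, and $u_{\mathcal H}\leq u_*$. The spheres $r=r_0$ are trapped, because both $\p_ur$ and $\p_vr$ are negative there.

The rays with $u_{\mathcal H}\leq u\leq u_*$ remain in $\{r_0<r\leq r_1\}$ for all $v$. Along them $\Omega^2\gtrsim\Omega^2|_{v=0}\,e^{2c_0v}$, by \eqref{eq:beta}. Hence
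\[
r_1-r_0\geq\int_{u_{\mathcal H}}^{u_*}N^{-1}\Omega^2(u,v)\di u\gtrsim e^{2c_0v}\int_{u_{\mathcal H}}^{u_*}\Omega^2(u,0)\di u\qquad\text{for all }v,
\]
which forces $u_*=u_{\mathcal H}$. The affine length $\int\Omega^2\di v$ of the generators of $\mathcal H^+$ is infinite.

The vector field $Y$ is geodesic. Along $\Cout$ the field $\Omega^2Y$ is parallel, and $\Omega$ has a positive limit because $\beta$ is integrable there. The integral curve of $Y$ from $\Cout$ to $\mathcal H^+$ at time $v$ has affine length
\[
\int_{r|_{\mathcal H^+}}^{\rout(v)}N\di r\geq\tfrac12\big(\rout(v)-r_1\big),
\]
which tends to infinity with $v$. This is the completeness of future null infinity in the sense of Christodoulou \cite{Christodoulou}. \qed

\subsection{End of the proof of Theorem \ref{thm:main}}

It remains to prove part (3). Let $R\geq r_1$. By \eqref{eq:localdecay}, $\phi_R\in L^2(0,\infty)$, so the convolution in \eqref{eq:conv} tends to zero. Thus $\chi\to0$ uniformly on $[r_0,R]$ as $v\to\infty$.

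By \eqref{eq:Dirac2}, the oscillation of $|\phi|$ on $[r_0,R]$ then tends to zero. With \eqref{eq:incoming} this gives
\[
\limsup_{v\to\infty}\ \sup_{r\leq R}|\phi|^2\lesssim\frac{\ve^2}{R-r_0}.
\]
The left-hand side is nondecreasing in $R$, so it vanishes. Hence $\varrho\to0$ locally uniformly.

By \eqref{eq:radial}, \eqref{eq:radialbound} and \eqref{eq:Morrey}, the oscillations of $\varpi$, $Q$ and $N$ on $[r_0,R]$ tend to zero. Since $|N(v,R)-1|\lesssim\ve^2R^{-1/2}$ and $R$ is arbitrary, $N\to1$ locally uniformly. By \eqref{eq:flux} and \eqref{eq:charge}, $\dot Q(\cdot,r_0)$ is integrable, so $Q(v,r_0)$ has a limit $Q_\infty$. This proves \eqref{eq:asymp}.

Next apply \eqref{eq:massflux} on $[v,v+1]$ with $S=0$. The second factor is $O(\ve)$ by \eqref{eq:incoming}, and the first tends to zero by \eqref{eq:charge}. So $\int_v^{v+1}|\dot M|\to0$.

Finally, let $v_n\to\infty$. Along a subsequence, $M(v_n)$ converges to some $M_*$. Along a further subsequence, the functions $r|_{\mathcal H^+}(v_n+\cdot)$ converge locally uniformly to a solution of
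\[
\frac{\mathrm dr}{\mathrm dv}=1-2M_*r^{-1}+Q_\infty^2r^{-2}
\]
which stays in $[r_0,r_1]$ for all time. For $\delta_0$ small, the right-hand side is strictly increasing on this interval. The only such solution is therefore the constant $r_+(M_*,Q_\infty)$. This proves the last assertion. \qed

\subsection{Proof of Theorem \ref{thm:noncrit}}

By \eqref{eq:initial}, Proposition \ref{prop:barrier} applies with $M'=M_0$, $v_1=0$ and any $T$. It bounds the last two terms in \eqref{eq:noncritest}. By Lemma \ref{lem:coeff}, the hypothesis \eqref{eq:H} holds in all of $\DD$. We may therefore use \eqref{eq:ER} with $v_1=0$ and $R=\infty$, which gives $E_\infty(v)\lesssim\ve^2$.

Now \eqref{eq:osc} and \eqref{eq:incoming} yield $|\varpi-M_0|+\varrho\lesssim\ve^2$ in $\DD$. Integrating \eqref{eq:radialbound} from $\Cout$ yields $r|N-1|\lesssim\ve^2$. This proves \eqref{eq:noncritest}. In particular $M(v)$ has bounded variation and a limit $M_\infty$. The convergence of the metric and of the electric field follows from \eqref{eq:asymp}. \qed

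\appendix

%%%%%%%%%%%%%%%%%%%%%%%%
\section{Derivation of the spherically symmetric Einstein--Dirac--Maxwell equations}\label{app}
%%%%%%%%%%%%%%%%%%%%%%%%

The reduction to filled shells is that of \cite{FSY}; time-dependent versions appear in \cite{VC,ZH,Tresoldi}. We include it to fix the normalizations.

Put $t=u+v$ and $x=v-u$, so that $g=\Omega^2(-\mathrm dt^2+\mathrm dx^2)+r^2g_{S^2}$. Use the orthonormal frame formed by $\Omega^{-1}\p_t$, $\Omega^{-1}\p_x$ and a frame on the spheres. With the Pauli matrices $\boldsymbol\sigma_i$, take
\[
\Gamma^0=-i\boldsymbol\sigma_1\otimes1,\qquad \Gamma^1=-\boldsymbol\sigma_2\otimes1,\qquad \Gamma^2=\boldsymbol\sigma_3\otimes\boldsymbol\sigma_1,\qquad \Gamma^3=\boldsymbol\sigma_3\otimes\boldsymbol\sigma_2,
\]
and $\overline\Psi=i\Psi^\dagger\Gamma^0$. The sources in \eqref{eq:EDM} are
\begin{gather*}
J^\mu=\sum_{j,a}iq_j\overline\Psi_{j,a}\Gamma^\mu\Psi_{j,a},\qquad T^D_{\mu\nu}=\sum_{j,a}\Re\big(\overline\Psi_{j,a}\Gamma_{(\mu}D_{\nu)}\Psi_{j,a}\big),\\
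4\pi T^M_{\mu\nu}=\mathcal F_{\mu\alpha}\mathcal F_\nu{}^\alpha-\tfrac14g_{\mu\nu}\mathcal F_{\alpha\beta}\mathcal F^{\alpha\beta}.
\end{gather*}

The skew-adjoint Dirac operator $\mathfrak D$ of the unit sphere has eigenvalues $-i\kappa$, $\kappa\in\mathbb Z\setminus\{0\}$, with multiplicity $2|\kappa|$; see \cite{CH}. Let $\Upsilon_{\kappa,a}$ be an orthogonal basis of the eigenspace, with equal norms. By rotation invariance $\sum_a|\Upsilon_{\kappa,a}|^2$ is constant, and we normalize it to be $(8\pi)^{-1}$. A filled shell is the family
\[
\Psi_a=r^{-1}\Omega^{-\frac12}\begin{pmatrix}\psi_+\\ \psi_-\end{pmatrix}\otimes\Upsilon_{\kappa,a},\qquad a=1,\dots,2|\kappa| .
\]
On a warped product,
\[
r\Omega^{\frac12}\,\Gamma^\mu D_\mu\,r^{-1}\Omega^{-\frac12}=-\frac i\Omega\begin{pmatrix}0&D_u\\ D_v&0\end{pmatrix}\otimes1+\frac1r\boldsymbol\sigma_3\otimes\mathfrak D,
\]
where on the right $D=\p-iqA$. This gives \eqref{eq:Dirac}.

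After summation over $a$, the tensors $J$ and $T^D$ are rotation invariant. The frame components of the current are
\[
4\pi r^2J^0=\frac1{2\Omega}\sum q\big(|\psi_+|^2+|\psi_-|^2\big),\qquad 4\pi r^2J^1=\frac1{2\Omega}\sum q\big(|\psi_+|^2-|\psi_-|^2\big),
\]
which gives \eqref{eq:Maxwell}. The spin connection in the directions $\p_u$ and $\p_v$ is a real multiple of $\boldsymbol\sigma_3\otimes1$, and it drops out of $T^D$. It follows that $4\pi r^2T^D_{uu}$, $4\pi r^2T^D_{vv}$ and $4\pi r^2T^D_{uv}$ are the quantities \eqref{eq:tau}. The angular trace is determined by $g^{\mu\nu}T^D_{\mu\nu}=-\sum m\overline\Psi\Psi$:
\[
4\pi r^2g^{AB}T^D_{AB}=\Omega^{-1}\sum\Re\big(i\kappa r^{-1}\bar\psi_+\psi_-\big).
\]
For the Maxwell field, $T^M_{uu}=T^M_{vv}=0$, $4\pi T^M_{uv}=\Omega^2Q^2r^{-4}$ and $4\pi g^{AB}T^M_{AB}=Q^2r^{-4}$.

With $T=T^D+T^M$, the spherically symmetric Einstein equations are
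\begin{gather*}
\p_u(\Omega^{-2}\p_ur)=-4\pi r\Omega^{-2}T_{uu},\qquad \p_v(\Omega^{-2}\p_vr)=-4\pi r\Omega^{-2}T_{vv},\\
\p_u(r\p_vr)=-\Omega^2+4\pi r^2T_{uv},\qquad \p_u\p_v\log\Omega=\Omega^2(1-\mu)r^{-2}-4\pi T_{uv}-4\pi\Omega^2g^{AB}T_{AB}.
\end{gather*}
Substituting the expressions above gives \eqref{eq:waver}--\eqref{eq:Ray}.

\begin{thebibliography}{99}

\bibitem{AKU} Y. Angelopoulos, C. Kehle, and R. Unger, \emph{The moduli space of dynamical spherically symmetric black hole spacetimes and the extremal threshold}, arXiv:2603.10378.

\bibitem{CH} R. Camporesi and A. Higuchi, \emph{On the eigenfunctions of the Dirac operator on spheres and real hyperbolic spaces}, J. Geom. Phys. \textbf{20} (1996), 1--18.

\bibitem{Chen} X. Chen, \emph{Global stability of Minkowski spacetime for a spin-1/2 field}, arXiv:2201.08280.

\bibitem{Christodoulou} D. Christodoulou, \emph{On the global initial value problem and the issue of singularities}, Class. Quantum Grav. \textbf{16} (1999), A23--A35.

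\bibitem{Dafermos} M. Dafermos, \emph{Spherically symmetric spacetimes with a trapped surface}, Class. Quantum Grav. \textbf{22} (2005), 2221--2232.

\bibitem{DRPrice} M. Dafermos and I. Rodnianski, \emph{A proof of Price's law for the collapse of a self-gravitating scalar field}, Invent. Math. \textbf{162} (2005), 381--457.

\bibitem{DRred} M. Dafermos and I. Rodnianski, \emph{The red-shift effect and radiation decay on black hole spacetimes}, Comm. Pure Appl. Math. \textbf{62} (2009), 859--919.

\bibitem{Daude} T. Daud\'e, \emph{Time-dependent scattering theory for charged Dirac fields on a Reissner--Nordstr\"om black hole}, J. Math. Phys. \textbf{51} (2010), 102504.

\bibitem{FKSY02} F. Finster, N. Kamran, J. Smoller, and S.-T. Yau, \emph{Decay rates and probability estimates for massive Dirac particles in the Kerr--Newman black hole geometry}, Comm. Math. Phys. \textbf{230} (2002), 201--244.

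\bibitem{FKSY03} F. Finster, N. Kamran, J. Smoller, and S.-T. Yau, \emph{The long-time dynamics of Dirac particles in the Kerr--Newman black hole geometry}, Adv. Theor. Math. Phys. \textbf{7} (2003), 25--52.

\bibitem{FSY} F. Finster, J. Smoller, and S.-T. Yau, \emph{Non-existence of black hole solutions for a spherically symmetric, static Einstein--Dirac--Maxwell system}, Comm. Math. Phys. \textbf{205} (1999), 249--262.

\bibitem{FSYperiodic} F. Finster, J. Smoller, and S.-T. Yau, \emph{Non-existence of time-periodic solutions of the Dirac equation in a Reissner--Nordstr\"om black hole background}, J. Math. Phys. \textbf{41} (2000), 2173--2194.

\bibitem{FS} S. Fournais and E. Skibsted, \emph{Zero energy asymptotics of the resolvent for a class of slowly decaying potentials}, Math. Z. \textbf{248} (2004), 593--633.

\bibitem{Gajic} D. Gajic, \emph{Charged scalar fields on Reissner--Nordstr\"om spacetimes I, II}, arXiv:2603.28874 and arXiv:2603.28861.

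\bibitem{Graf} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. \textbf{132} (1990), 73--101.

\bibitem{Jabiri} F. E. Jabiri, \emph{Static spherically symmetric Einstein--Vlasov bifurcations of the Schwarzschild spacetime}, arXiv:2001.08645.

\bibitem{LMZ} P. G. LeFloch, Y. Ma, and W. Zhang, \emph{The global nonlinear stability of Minkowski spacetime with self-gravitating massive Dirac fields}, arXiv:2510.20626.

\bibitem{LukOh} J. Luk and S.-J. Oh, \emph{Strong cosmic censorship in spherical symmetry for two-ended asymptotically flat initial data II: the exterior of the black hole region}, Ann. PDE \textbf{5} (2019), 6.

\bibitem{MZ} S. Ma and L. Zhang, \emph{Sharp decay estimates for massless Dirac fields on a Schwarzschild background}, J. Funct. Anal. \textbf{282} (2022), 109375; arXiv:2008.11429.

\bibitem{Melnyk} F. Melnyk, \emph{Scattering on Reissner--Nordstr{\o}m metric for massive charged spin $1/2$ fields}, Ann. Henri Poincar\'e \textbf{4} (2003), 813--846.

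\bibitem{Mourre} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. \textbf{78} (1981), 391--408.

\bibitem{Rein} G. Rein, \emph{Static solutions of the spherically symmetric Vlasov--Einstein system}, arXiv:gr-qc/9304028.

\bibitem{Tresoldi} L. Tresoldi, \emph{Nonlinear stability of Schwarzschild black holes for the Einstein--massless Dirac system in spherical symmetry}, arXiv:2611.03708.

\bibitem{VdM} M. Van de Moortel, \emph{Decay of weakly charged solutions for the spherically symmetric Maxwell--charged-scalar-field equations on a Reissner--Nordstr\"om exterior space-time}, arXiv:1804.04297.

\bibitem{VC} J. F. Ventrella and M. W. Choptuik, \emph{Critical phenomena in the Einstein--massless-Dirac system}, arXiv:gr-qc/0304007.

\bibitem{ZH} B. Zeller and R. Hiptmair, \emph{Conservative discretization of the Einstein--Dirac equations in spherically symmetric spacetime}, arXiv:gr-qc/0607128.

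\bibitem{ZW} P. Zhao and X. Wu, \emph{On the local existence for the characteristic initial value problem for the Einstein--Dirac system}, arXiv:2509.04167.

\end{thebibliography}
\end{document}
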